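\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Maximal estimates for variable curves]{Maximal estimates for averages\\ over variable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the maximal operator given by a smooth family of curves $\gamma(x,t,\cdot)$ in $\R^n$, the supremum being taken over the real parameter $t$. We extend Sogge's variable coefficient circular maximal theorem to every dimension: under a stable, coordinate-free curvature condition, $M$ is bounded on $L^p$ for an explicit range of finite $p$. In particular, the helical maximal theorem in $\R^3$, with its sharp range $p>3$, survives every small smooth perturbation of the family of curves. The range $p>n$ in $\R^n$ survives every small translation invariant perturbation.
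\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge2$, write $z=(x,t)\in\R^n\times\R$, and let $\gamma(z,s)\in\R^n$ be a smooth function on an open subset of $\R^{n+1}\times\R$ such that
\begin{equation}\label{basic}
\partial_s\gamma\ne0,\qquad \det\partial_x\gamma\ne0 .
\end{equation}
Given a smooth function $\psi$ with compact support in the domain of $\gamma$, we set
\[
Af(z)=\int f(\gamma(z,s))\psi(z,s)\,ds,\qquad Mf(x)=\sup_t|Af(x,t)|.
\]
We ask for which families $\gamma$ and exponents $p$ the operator $M$ is bounded on $L^p$.

The model case is the family of dilates of a nondegenerate curve:
\begin{equation}\label{dil}
\gamma(x,t,s)=x-tc(s),\qquad t>0,\qquad \det(c',\dots,c^{(n)})\neq0 .
\end{equation}
For $n=2$ Bourgain \cite{B1} obtained the range $p>2$. For $n=3$ the first bound is due to Pramanik and Seeger \cite{PS}, and the sharp range $p>3$ was found by Ko, Lee and Oh \cite{KLO} and by Beltran, Guo, Hickman and Seeger \cite{BGHS}. After the progress in \cite{KLO2,GMO,OW}, Gan, Oh and Shin \cite{GOS} recently reached the sharp range $p>n$ in all dimensions.

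In the plane, neither dilations nor translation invariance are essential. Sogge \cite{So} proved that the range $p>2$ holds under his \emph{cinematic curvature} condition, which is open and independent of coordinates; see also \cite{MSS,BHS}. As far as we know, no counterpart of this theorem has been available for curves in $\R^n$, $n\ge3$, for any finite $p$. (Fixed-time Sobolev estimates for a class of variable curves in $\R^3$ are in \cite{PS2}.) It is not obvious that there should be one, since several Euclidean estimates in three or more dimensions are destroyed by variable coefficients \cite{B2}. In this paper we prove such a theorem.

Our conditions concern the two-dimensional planes
\[
P(z,s)=\{v\in\R^{n+1}:\ \partial_z\gamma(z,s)\,v\in\R\,\partial_s\gamma(z,s)\}.
\]
The plane $P(z,s)$ is tangent to the surface of those parameters whose curves pass through the point $\gamma(z,s)$. Let $Y^1(z,s),Y^2(z,s)$ be a smooth basis of $P(z,s)$, and put
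\[
W_{\nu,\xi}(z,s)=(\nu\cdot Y^1)(\xi\cdot Y^2)-(\nu\cdot Y^2)(\xi\cdot Y^1),\qquad \nu,\xi\in\R^{n+1}.
\]

\begin{defn}
We say that $\gamma$ is \emph{cinematic} if, for all linearly independent $\nu,\xi$, the function $W_{\nu,\xi}$ does not vanish to infinite order in $s$ at any point of $\supp\psi$. We say that $\gamma$ is \emph{of type $k$} if the vectors $\partial_s^rY^a$, $a=1,2$, $0\le r\le k$, span $\R^{n+1}$ at every point of $\supp\psi$.
\end{defn}

Both properties are independent of the basis, the coordinates and the parametrization of the curves. By compactness they are stable under small smooth perturbations, and a cinematic family is of type $k$ for some $k$. For $n=2$, Sogge's condition implies that $\gamma$ is cinematic and of type $1$. For \eqref{dil} we may take $Y^1=(c',0)$ and $Y^2=(c,1)$. Then $W_{\nu,\xi}$ is, up to sign, the Wronskian of $\nu\cdot(c,1)$ and $\xi\cdot(c,1)$, so \eqref{dil} is cinematic and of type $n-1$.

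\begin{thm}\label{main}
Suppose that $\gamma$ satisfies \eqref{basic}, is cinematic, and is of type $k$. Then
\[
\|Mf\|_{L^p(\R^n)}\le C\|f\|_{L^p(\R^n)},\qquad f\in\mathcal S(\R^n),
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $p>\max(2,\,2k-1)$;
\item[(ii)] $p>k+1$, and $\gamma(x,t,s)=x-c(t,s)$ is translation invariant.
\end{enumerate}
If $\psi\ge0$ and $\psi\not\equiv0$, the estimate fails for $p\le2$.
\end{thm}

For the family \eqref{dil}, part (ii) is the theorem of \cite{GOS}, and we claim no novelty in that case. Since that family gives an unbounded operator for $p\le n$ (see \cite{KLO,KLO2}), the exponent $k+1$ cannot be lowered in general. The ranges (i) and (ii) coincide for $k\le2$, which covers all perturbations of the helix in $\R^3$. For $k\ge3$ we do not know whether $2k-1$ can be replaced by $k+1$. Finite type alone does not suffice: rotating segments in the plane form a family of type $1$, and Nikodym sets rule out every $p<\infty$.

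The theorem also controls arbitrarily small dilations.

\begin{cor}\label{small}
Let $c(x,t,s)$ be smooth and $\psi\in C_c^\infty(\R^n\times\R)$. Suppose that $\det(\partial_sc,\dots,\partial_s^nc)(x,0,s)\neq0$ on $\supp\psi$. If $t_0>0$ is small, then
\[
f\mapsto\sup_{0<t<t_0}\Big|\int f\big(x-t\,c(x,t,s)\big)\psi(x,s)\,ds\Big|
\]
is bounded on $L^p(\R^n)$ for $p>\max(2,2n-3)$. If $c$ does not depend on $x$, it is bounded for $p>n$.
\end{cor}

A family of space curves can behave better than the dilates of the helix. Consider $c(t,s)=(t^{a_1}s,t^{a_2}s^2,t^{a_3}s^3)$, $s,t>0$, where $a_1,a_2/2,a_3/3$ are distinct. For fixed $t$, after a linear change of variables, $P$ is spanned by $(1,2s,3s^2,0)$ and $(0,(a_2-2a_1)s^2,(a_3-3a_1)s^3,1)$. The only linear relation among the $2\times2$ minors $p_{ij}$ of these vectors is $3p_{12}=(a_2-2a_1)p_{34}$. It is not given by a decomposable $2$-form, so the family is cinematic. It is of type $1$ when $a_1+a_3\ne2a_2$, and then $M$ is bounded on $L^p$ exactly for $p>2$.

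\medskip
We now describe the proof. We regard $Af$ as a superposition of functions, one for each $s$, which are constant on the leaves of a foliation by surfaces. The degeneracy of a frequency changes as one moves along a leaf. A stopping time argument splits each leaf, in a frequency dependent way, into squares on which the degeneracy is essentially constant. The squares of side $\ell$ cluster near an algebraic curve, so there are only about $1/\ell$ of them. This is exactly the number that an estimate against $n$-dimensional measures can absorb. On each square we decouple along the flows of the vector fields $\partial_s^rY^a$, keeping a weight in the denominator. The weight is again an average over the same curves, and this yields a self-improving inequality. The resulting bound loses $\lambda^\vep$ at frequency $\lambda$. The cinematic condition is used only to remove this loss, by a broad--narrow argument.

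Several ingredients come from earlier work. The passage to fractal measures and the use of an induction quantity follow \cite{KLO}. Decoupling was first applied to these averages in \cite{PS}, where the iteration in small steps also appears, and its transfer to variable coefficients by linearizing on small boxes is from \cite{BHS}. The weighted inequality is a form of the refined decoupling of \cite{GIOW}; see \cite{CLPY} for the moment curve, and \cite{G6,GGW} for decoupling in the related problem of restricted projections. The broad--narrow dichotomy is due to Bourgain and Guth \cite{BG}, and the cinematic condition is a smooth version of the nonconcentration hypothesis in \cite{He}.

\medskip
\noindent\emph{Structure of the paper.}
Section \ref{sec2} states two estimates against $n$-dimensional measures and carries out the stopping time decomposition. The first estimate is proved in Section \ref{sec3} and the second in Section \ref{sec4}. Section \ref{sec5} contains the proofs of Theorem \ref{main} and Corollary \ref{small}.

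\section{Reductions and preliminaries}\label{sec2}

\noindent{\bf Notation.} We put $d=n-1$ and $N=n+1$. Given a small $\vep>0$ and a frequency $\lambda\ge1$, we let $K$ be a power of $2$ with $\lambda^\vep\le K<2\lambda^\vep$. Implicit constants may depend on $\gamma$, on the Lebesgue exponents and on $\vep$. In expressions such as $K^C$, the exponent $C$ is \emph{independent of $\vep$}. The letter $L_0$ denotes an arbitrarily large exponent. The side length of a square $U$ is $\ell(U)$.

\subsection{Estimates with $n$-dimensional measures}\label{sec21}
By a partition of unity we may assume that $\psi$ is supported near a point at which, say, $\partial_s\gamma_1\ne0$. Taking $\gamma_1$ as the parameter, we have
\[
\gamma(z,s)=(s,\pi(z,s)),\qquad \pi(z,s)\in\R^d,\qquad P(z,s)=\ker\partial_z\pi(z,s).
\]
Choose a linear map $u:\R^N\to\R^2$ which is injective on $P$ at the given point. For each nearby $s$,
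\[
(y,u)=(\pi(z,s),u(z))
\]
is a system of coordinates, which we call the \emph{$s$-coordinates}. We take a ball $B$ and an interval $I$, $|I|\le1$, which are much smaller than the domain of these coordinates, and assume $\supp\psi\subset B\times I$.

From now on $Y^a(\cdot,s)$ is the field $\partial/\partial u_a$ of the $s$-coordinates. As $u(Y^a)$ is constant, in the $s$-coordinates we have
\[
\partial_s^rY^a(\cdot,s)=v^a_r(y,u,s)\cdot\partial_y,\qquad r\ge1 .
\]
If $\gamma$ is of type $k$, then
\begin{equation}\label{type}
\max_{a=1,2}\ \max_{1\le r\le k}|\eta\cdot v_r^a|\gtrsim|\eta|,\qquad \eta\in\R^d .
\end{equation}
If $\gamma$ is cinematic, compactness gives an integer $m\ge\max(k,2)$ such that
\begin{equation}\label{cin}
\max_{0\le r\le m}|\partial_s^rW_{\nu,\xi}|\gtrsim|\nu\wedge\xi| .
\end{equation}
In the translation invariant case $\pi(z,s)=x'-\Gamma(x_1-s,t)$ for some $\Gamma$, where $x=(x_1,x')$. We then take $u=(x_1,t)$, so that \emph{$v_r^a$ does not depend on $y$}. To treat both parts of the theorem at once, we introduce two settings:
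\[
\begin{array}{lll}
\text{general:}&\Lambda=\lambda^{1/2},&e(i)=\max(i,2i-2);\\[2pt]
\text{translation invariant:}&\Lambda=K,&e(i)=i .
\end{array}
\]
In either setting the range in Theorem \ref{main} is $p>p_\circ:=e(k)+1$.

For a function $f$ on $I\times\R^d$, let
\[
Tf(z)=\int_If(s,\pi(z,s))\,ds,
\]
and let $\widehat f$ be the Fourier transform in $y$ alone. Set $\mathbb A_\lambda=\{\eta:\lambda/2\le|\eta|\le2\lambda\}$. Throughout, $\mu$ is a positive measure on $B$ which gives mass at most $r^n$ to every ball of radius $r$. All estimates are uniform in $\mu$. Theorem \ref{main} will follow from the next two propositions.

\begin{prop}\label{loss}
Let $\gamma$ be of type $k$. If $|f|\le1$ and $\widehat f$ is supported in $\{|\eta|\le\lambda\}$, then $\int|Tf|^{p_\circ}d\mu\lesssim\lambda^\vep\|f\|_1$ for every $\vep>0$.
\end{prop}

\begin{prop}\label{gain}
Let $\gamma$ be cinematic and $q=m(m+1)$. There is a $\delta_\ast>0$ such that $\int|Tf|^qd\mu\lesssim\lambda^{-\delta_\ast}\|f\|_1$ whenever $|f|\le1$ and $\widehat f$ is supported in $\mathbb A_\lambda$.
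\end{prop}

For a square $U\subset\R^2$ of side $\ell$, let $B_U=\{z\in B:u(z)\in U\}$. The part of $B_U$ on which $\pi(\cdot,s)$ lies in a given cube of side $1/\lambda$ has $\mu$-measure $O(\ell(1+\lambda\ell)\lambda^{-d})$, as one sees by covering it with balls of radius $\min(\ell,1/\lambda)$. Hence
\begin{equation}\label{triv}
\int_{B_U}TH\,d\mu\lesssim\ell(1+\lambda\ell)\|H\|_1
\end{equation}
if $H\ge0$ and $H(s,y)\sim H(s,y')$ for $|y-y'|\le1/\lambda$. When $\widehat f$ is supported in $\{|\eta|\lesssim\lambda\}$, the function $|f|$ has a majorant $H$ of this kind with $\|H\|_1\lesssim\|f\|_1$. This disposes of bounded frequencies, and we assume below that $\lambda$ is large in terms of $\vep$.

\subsection{Decoupling and regular scales}\label{sec22}
Let $\mathbf m_i(\sigma)=\big(\sigma^{i-l}/(i-l)!\big)_{0\le l<i}\in\R^i$. We use the theorem of Bourgain, Demeter and Guth \cite{BDG} in the following form. Divide a unit interval containing $0$ into $K$ equal intervals $J$. If the Fourier transform of $F_J$ is supported in an $O(K^{-i})$-neighborhood of $\mathbf m_i(J)$, then for $j\ge1$
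\begin{equation}\label{BDG}
\Big\|\sum_JF_J\Big\|_{L^{2j}(\R^i)}^{2j}\lesssim K^{\vep+(j-\frac{i(i+1)}2)_+}\Big(\sum_J\|F_J\|_{L^{2j}(\R^i)}^2\Big)^j .
\end{equation}
The same holds for the curve $-\mathbf m_i$. We also need the following case of H\"older's inequality, for positive numbers $x_J,S_J$:
\begin{equation}\label{holder}
\Big(\sum x_J^2\Big)^j\Big(\sum S_J\Big)^{1-j}\le\sum x_J^{2j}S_J^{1-j}.
\end{equation}

Fix $b=k+2$. For a nonzero vector $c=(c_1,\dots,c_k)$ and $0<\theta\le1$, put
\[
L(\theta)=\max_{1\le r\le k}|c_r|\theta^r,
\]
and let $i(\theta)$ be an index at which the maximum is attained. By a \emph{scale} we mean one of the numbers $\theta=1,K^{-1},K^{-2},\dots$. A scale is \emph{regular} if
\[
\theta\le K^{-b}\quad\text{and}\quad|c_r|\theta^r\le K^{-b}L(\theta)\ \text{ for all }r\ne i(\theta).
\]
The ratio of two nonzero terms changes by a factor of at least $K$ from one scale to the next. So the number of irregular scales is bounded in terms of $k$ and $b$. Since $L(\theta/K)\ge K^{-i(\theta)}L(\theta)$, for every scale $\theta_\ast$ we have
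\begin{equation}\label{tele}
\prod_{\theta>\theta_\ast}K^{-i(\theta)}\le L(\theta_\ast)/L(1),
\end{equation}
the product being taken over scales.

\subsection{Decomposition on the Fourier side}
Take $\chi\in\mathcal S(\R^d)$ which does not vanish on $[-1,1]^d$ and has Fourier support in the unit ball. Take $\widetilde\chi\in C_c^\infty([-1,1]^d)$ with $\sum_{\kappa\in\mathbb Z^d}(\widetilde\chi\chi)(\cdot-\kappa)=1$. Put
\[
y_\kappa=\kappa/\Lambda,\qquad\chi_\kappa(y)=\chi(\Lambda y-\kappa),\qquad\widetilde\chi_\kappa(y)=\widetilde\chi(\Lambda y-\kappa).
\]
We keep only the $O(\Lambda^d)$ indices $\kappa$ for which $\supp\widetilde\chi_\kappa$ meets $\pi(2B\times I)$.

\begin{defn}
A \emph{block} is a function $g(s,y)=\sum_\kappa\widetilde\chi_\kappa(y)G_\kappa(s,y)$ with
\[
|G_\kappa|\lesssim K,\qquad \sum_\kappa\|G_\kappa(s,\cdot)\|_2^2\lesssim1,
\]
together with the following data: a square $U$ of side $\ell\le1/K$, an index $a\in\{1,2\}$, a vector $c\in\R^k$ with $|c|\sim\lambda$, and sets $\Sigma_\kappa(s)\subset\{|\eta|\sim\lambda\}$ which support $\widehat G_\kappa(s,\cdot)$. We require that
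\begin{equation}\label{block}
\big|(\Lambda^{-1}\partial_y)^\alpha(\ell\partial_u)^\beta\big(\eta\cdot v_r^a(y,u,s)-c_r\big)\big|\lesssim_{\alpha,\beta}K^{-b}|c_r|+\Lambda
\end{equation}
for $1\le r\le k$, $\eta\in\Sigma_\kappa(s)$, $|y-y_\kappa|\le10n/\Lambda$, $u\in3U$ and all $\alpha,\beta$. We write $[g]^2=\sum_\kappa\|G_\kappa\|^2_{L^2(I\times\R^d)}$.
\end{defn}

\begin{lem}\label{decomp}
Let $|f|\le1$, let $\widehat f$ be supported in $\mathbb A_\lambda$, and let $U_0$ be a square of side $\ell_0\le1/K$ which meets $u(B)$. There is a family of blocks $g$, with squares $U_g\subset U_0$, such that $Tf=\sum_g\mathbf 1_{B_{U_g}}Tg$ on $B_{U_0}$ and
\[
\sum_g\mathbf 1_{U_g}\lesssim K^C,\qquad\sum_g\ell(U_g)[g]^2\lesssim K^C\ell_0\|f\|_1,\qquad\ell(U_g)\gtrsim\min\Big(\ell_0,\frac\Lambda{K\lambda}\Big).
\]
\end{lem}

\begin{proof}
Fix $s$ and $\kappa$. We decompose $f_\kappa=\chi_\kappa f(s,\cdot)$, whose Fourier transform is supported where $|\eta|\sim\lambda$, by Fourier multipliers. Recall that a multiplier $\Theta(\mathcal L\eta)$, with $\mathcal L$ linear, has norm $O(\|\widehat\Theta\|_1)$ on $L^\infty$, whatever $\mathcal L$ is.

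Divide $U_0$ into $K^2$ equal squares, and repeat. Let $D=\lceil1/\vep\rceil$. For a square $U$ in this tree, with center $u_U$ and side $\ell$, consider the linear forms in $\eta$
\[
h_\beta=h^{a,r}_{U,\beta}(\eta)=(\ell\partial_u)^\beta(\eta\cdot v_r^a)(y_\kappa,u_U,s),\qquad|\beta|\le D .
\]
Let $0\le\phi\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
\[
m_U(\eta)=\prod_{a=1}^2\prod_{r=1}^k\phi\bigg(\frac{\sum_{1\le|\beta|\le D}h_\beta^2}{\Lambda^2+K^{-2b}h_0^2}\bigg).
\]
Each factor is a symbol of order zero in the variables $h_0/(K^b\Lambda)$ and $h_\beta/\Lambda$, $\beta\ne0$, which are $O(\lambda)$. Its norm on bounded functions of frequency $O(\lambda)$ is therefore $O(\log\lambda)$. If $\lambda\ell\ll\Lambda$, then $m_U(\eta)=1$ for $|\eta|\sim\lambda$. So the multipliers
\[
\mathfrak m_U=m_U\prod_{U'\supsetneq U}(1-m_{U'})
\]
vanish after $O(1/\vep)$ generations, and $\sum_{U\ni u}\mathfrak m_U=1$ for each $u\in U_0$. Their norms on $L^\infty$ are bounded by a power of $\log\lambda$, hence are $O(K)$.

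Next, take a smooth partition of unity on $[-C\lambda,C\lambda]$ subordinate to $O(K^b\log\lambda)$ intervals, an interval with center $c$ having length about $K^{-b}|c|+\Lambda$. Apply it to each of the $2k$ forms $h^{a,r}_{U,0}$. This splits $\mathfrak m_U$ into $O(K^C)$ multipliers, indexed by the centers $(c^a_r)$. For one of these multipliers, let $\Sigma_\kappa(s)$ be its support in $\{|\eta|\sim\lambda\}$ and let $G_\kappa(s,\cdot)$ be the result of applying it to $f_\kappa$. By \eqref{type}, unless all $G_\kappa$ vanish, there is an $a$ for which $c=(c_r^a)_r$ satisfies $|c|\sim\lambda$.

On $\Sigma_\kappa(s)$, \eqref{block} holds at $(y_\kappa,u_U)$ for $\alpha=0$ and $|\beta|\le D$. Since $\lambda\ell^{D}\le1$, Taylor's formula extends it to all $\beta$ and all $u\in3U$. Moving $y$ by $O(1/\Lambda)$, or applying $\Lambda^{-1}\partial_y$, contributes $O(\lambda/\Lambda)=O(\Lambda)$ in the general setting and nothing in the translation invariant one. Thus we obtain blocks, and all assertions are clear except the bound for $\sum\ell(U_g)[g]^2$.

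By Plancherel's theorem and $\sum_\kappa\|\chi_\kappa f\|_2^2\lesssim\|f\|_1$, that bound follows from this claim: for fixed $\eta$, at most $O(K^b\ell_0/\ell)$ squares $U$ of side $\ell$ have $m_U(\eta)\ne1$. Indeed, apart from $\mathfrak m_{U_0}$, only the children of such squares have multipliers which are nonzero at $\eta$.

If $m_U(\eta)\ne1$, then $\max_{\beta\ne0}|h_\beta|\gtrsim\Lambda+K^{-b}|h_0|$ for some $a,r$. Let $h$ be the Taylor polynomial of degree $D$ of $\eta\cdot v_r^a(y_\kappa,\cdot,s)$ at the center of $U_0$. Replacing the function by $h$ changes each $h_\beta$ by $O(1)$, which is much less than $\Lambda$. It follows that $h\not\equiv0$ and that every $u\in U$ satisfies
\[
|h(u)|\lesssim\max_{\beta\ne0}\,(K^b\ell)^{|\beta|}|\partial^\beta h(u)| .
\]
Then $|h(u)|\lesssim(K^b\ell)^l|\partial_\omega^lh(u)|$ for some $l\ge1$ and for one of $D+1$ fixed, pairwise nonparallel directions $\omega$. On a line in direction $\omega$ on which $h\not\equiv0$, this forces $u$ to be within $O(K^b\ell)$ of one of the at most $D$ complex roots of $h$. So these $u$ form a subset of $U_0$ of area $O(K^b\ell\ell_0)$, which proves the claim.
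\end{proof}

\section{Weighted decoupling estimates}\label{sec3}
In Sections \ref{sec31} and \ref{sec32} we fix a block $g$ with data $U,\ell,a,c$, and write $Y=Y^a$ and $v_r=v_r^a$.

\subsection{The weight}\label{sec31}
Consider the norm $|y|_{\kappa,s}=|y|+\sup_{\eta\in\Sigma_\kappa(s)}|\eta\cdot y|$, and define
\begin{align*}
G_\kappa^\ast(s,y)&=\sup_{y'}\frac{|G_\kappa(s,y')|}{(1+\Lambda|y-y_\kappa|+K^{-b}|y-y'|_{\kappa,s})^d},\\
H(s,y)&=\sum_\kappa G_\kappa^\ast(s,y)^2+(1+|y|)^{-n}\sum_\kappa\|G_\kappa(s,\cdot)\|_2^2 .
\end{align*}
A linear change of variables makes $|\cdot|_{\kappa,s}$ comparable to the Euclidean norm, and then $\widehat G_\kappa(s,\cdot)$ is supported in a ball of radius $O(1)$. Peetre's maximal inequality \cite[1.4.1]{Tr} gives $\|G_\kappa^\ast(s,\cdot)\|_2\lesssim K^{bd}\|G_\kappa(s,\cdot)\|_2$. Therefore
\begin{equation}\label{H1}
|g|^2\lesssim H\lesssim K^2,\qquad\|H\|_1\lesssim K^C[g]^2 .
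\end{equation}
From the definition, $H(s,y)\sim H(s,y')$ whenever
\begin{equation}\label{H2}
\Lambda|y-y'|\lesssim1\quad\text{and}\quad|\eta\cdot(y-y')|\lesssim K^b(1+\Lambda|y-y_\kappa|)
\end{equation}
for all $\kappa$ and all $\eta\in\Sigma_\kappa(s)$. In particular this is so when $|y-y'|\lesssim K/\lambda$.

For an interval $J$ we put
\[
F_J(z)=\int_{J\cap I}g(s,\pi(z,s))\,ds,\qquad S_J(z)=\int_{J\cap I}H(s,\pi(z,s))\,ds,
\]
and we write $F=F_I=Tg$ and $S=S_I=TH$. Intervals on which all $G_\kappa$ vanish almost everywhere are discarded, so that $S_J>0$. The second term of $H$ is there to absorb errors, through the inequality
\begin{equation}\label{err}
\sum_\kappa\int_{J\cap I}\|\widehat G_\kappa(s,\cdot)\|_1\,ds\lesssim\lambda^dS_J(z)^{1/2},\qquad z\in2B .
\end{equation}
Finally, let $\Omega_\tau=\{z\in(1+\tau)B:u(z)\in(1+\tau)U\}$ for $0\le\tau\le1$.

\subsection{Decoupling along flows}\label{sec32}
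Let $\theta_\ast$ be the largest scale at which the inequality
\begin{equation}\label{go}
L(\theta)\ge K^b\max(1/\ell,\ \theta\Lambda)
\end{equation}
fails. Since $L(\theta)\lesssim\lambda\theta$, there are at most $1+1/\vep$ scales $\theta>\theta_\ast$.

\begin{lem}\label{step}
Let $\theta>\theta_\ast$ be a regular scale, $i=i(\theta)$, $j\ge1$ and $\tau\le3/4$. Let $J$ be an interval of length $\theta$, divided into $K$ equal intervals $J'$. Then, for some $\tau'=\tau+O(1/K)$,
\[
\int_{\Omega_\tau}\frac{|F_J|^{2j}}{S_J^{j-1}}\,dz\lesssim K^{\vep+(j-\frac{i(i+1)}2)_+}\sum_{J'}\int_{\Omega_{\tau'}}\frac{|F_{J'}|^{2j}}{S_{J'}^{j-1}}\,dz+\lambda^{-L_0}\int_{\Omega_1}S_J\,dz .
\]
\end{lem}

\begin{proof}
Write $L=L(\theta)$ and fix $s_J\in J\cap I$. Consider the vector fields
\[
X_l=L^{-1}\theta^l\,\partial_s^lY(\cdot,s_J),\qquad0\le l<i .
\]
For $w\in\R^i$ with $|w|\le2K^{b-1}$, let $\Phi_w$ be the time one flow of $\sum w_lX_l$. By \eqref{go}, $\Phi_w$ moves points by $O(\ell/K)$ and its Jacobian is comparable to $1$.

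Fix $s\in J\cap I$ and put $\sigma=(s_J-s)/\theta$. Taylor expansion about $s$ shows that, in the $s$-coordinates,
\begin{equation}\label{X}
LX_l=\delta_{l0}\,\partial_{u_a}+\sum_{r=\max(l,1)}^k\frac{\sigma^{r-l}}{(r-l)!}\,\theta^rv_r\cdot\partial_y+\theta^{k+1}v_\ast\cdot\partial_y,
\end{equation}
where $v_\ast$ and its derivatives are bounded. Pass to the scaled coordinates $(\Lambda y,u/\ell)$. By \eqref{go}, the coefficients of $X_l$ in these coordinates are $O(K^{-b})$, together with all their derivatives. Moreover $L\gtrsim\lambda\theta^k$, so $\lambda\theta^{k+1}\lesssim K^{-b}L$. Hence \eqref{block}, \eqref{go} and the regularity of $\theta$ give, for $\eta\in\Sigma_\kappa(s)$,
\begin{equation}\label{freq}
X_l(\eta\cdot y)=\pm\frac{\sigma^{i-l}}{(i-l)!}+O(K^{-b})
\end{equation}
when $|y-y_\kappa|\le10n/\Lambda$ and $u\in3U$. The sign is that of $c_i$, and the bound for the error also holds for its derivatives in the scaled coordinates. For arbitrary $y$, the mean value theorem gives $|X_l(\eta\cdot y)|\lesssim1+\Lambda|y-y_\kappa|$. Here we use $\theta\lambda/L\le\Lambda$ in the general setting, and the fact that $v_r$ is independent of $y$ in the other.

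We draw two conclusions for $z\in\Omega_{7/8}$. First, the points $y=\pi(z,s)$ and $y'=\pi(\Phi_wz,s)$ satisfy \eqref{H2}. Consequently
\begin{equation}\label{const}
S_{J'}(\Phi_wz)\sim S_{J'}(z).
\end{equation}
Second, if $\widetilde\chi_\kappa(\pi(\Phi_wz,s))\ne0$ for some $w$, then integration of \eqref{freq} along the flow gives
\[
\eta\cdot\pi(\Phi_wz,s)=\eta\cdot\pi(z,s)\pm w\cdot\mathbf m_i(\sigma)+\mathcal R(w),\qquad|\partial_w^\alpha\mathcal R|\lesssim K^{-b|\alpha|}.
\]
The function $\widetilde\chi_\kappa(\pi(\Phi_wz,s))$ obeys the same derivative bounds as $\mathcal R$. With $\phi$ as in the proof of Lemma \ref{decomp}, consider
\[
w\mapsto\phi(|w|/K^{b-1})\,F_{J'}(\Phi_wz).
\]
Expand $G_\kappa$ by Fourier inversion and integrate by parts in $w$. As $b-1=k+1$, we find that this function has Fourier support in the $K^{-k}$-neighborhood of $\pm\mathbf m_i((s_J-J')/\theta)$, up to an error. By \eqref{err}, the error has norm $O(\lambda^{-L_0}S_J(z)^{1/2})$ in $L^{2j}(\R^i)$.

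We may now apply \eqref{BDG}, followed by \eqref{holder} with the numbers $S_{J'}(z)$. Using \eqref{const}, we get
\begin{multline*}
\int_{|w|\le K^{b-1}}\frac{|F_J|^{2j}}{S_J^{j-1}}(\Phi_wz)\,dw\\
\lesssim K^{\vep+(j-\frac{i(i+1)}2)_+}\sum_{J'}\int_{|w|\le2K^{b-1}}\frac{|F_{J'}|^{2j}}{S_{J'}^{j-1}}(\Phi_wz)\,dw+\lambda^{-L_0}S_J(z).
\end{multline*}
Integrate over $z\in\Omega_{\tau+O(1/K)}$ and change variables $z\mapsto\Phi_wz$ for each $w$. This gives the lemma.
\end{proof}

\begin{prop}\label{tree}
For $j\ge1$ we have
\[
\int_{\Omega_{1/2}}|F|^{2j}S^{1-j}\,dz\lesssim K^C\Delta_j\,\ell^2[g]^2,\qquad
\Delta_j:=\prod_{\theta>\theta_\ast}K^{-\min(j,\,i(\theta)(i(\theta)+1)/2)} .
\]
Furthermore,
\begin{equation}\label{count}
\prod_{\theta>\theta_\ast}K^{-e(i(\theta))}\lesssim K^{2b}(\lambda\ell)^{-1}.
\end{equation}
\end{prop}

\begin{proof}
Start from a unit interval containing $I$ and subdivide it down to length $\theta_\ast$. At a regular scale we use Lemma \ref{step}. At an irregular scale we use the Cauchy--Schwarz inequality and \eqref{holder}, which cost $K^j$. The irregular scales and the factors $K^\vep$ contribute $K^C$ in total. For $|J|=\theta_\ast$, \eqref{H1} gives $|F_J|^2\lesssim\theta_\ast S_J$, and so $|F_J|^{2j}S_J^{1-j}\lesssim\theta_\ast^jS_J$. The first estimate follows, since $\int_{\Omega_1}S\,dz\lesssim\ell^2\|H\|_1$.

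If $L(\theta_\ast)<K^b/\ell$, then \eqref{count} follows from \eqref{tele} and $e(i)\ge i$. This always happens in the translation invariant setting, where $\theta\Lambda\le K\le1/\ell$. Otherwise we are in the general setting and $L(\theta_\ast)<K^b\theta_\ast\lambda^{1/2}$. Then \eqref{tele} gives
\[
\prod_{\theta>\theta_\ast}K^{-(2i(\theta)-2)}\lesssim\Big(\frac{L(\theta_\ast)}{\lambda\theta_\ast}\Big)^2\le K^{2b}\lambda^{-1}.\qedhere
\]
\end{proof}

To pass to the measure $\mu$, suppose that $\ell\ge K^2/\lambda$. For $z\in B_U$, the function $w\mapsto\phi(|w|/K)F(z+w/\lambda)$ on $\R^N$ has Fourier support in a ball of radius $O(1)$, up to an error controlled by \eqref{err}. Bernstein's inequality yields
\[
|F(z)|^{2j}\lesssim\lambda^N\int_{|z'-z|\le2K/\lambda}|F(z')|^{2j}\,dz'+\lambda^{-L_0}S(z)^j .
\]
The weight $S$ is essentially constant on the ball of integration, and a ball of this radius has $\mu$-measure $O(K^n\lambda^{-n})$. Estimating the last term by \eqref{triv} and \eqref{H1}, we obtain
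\begin{equation}\label{tomu}
\int_{B_U}|F|^{2j}S^{1-j}\,d\mu\lesssim K^n\lambda\int_{\Omega_{1/4}}|F|^{2j}S^{1-j}\,dz+\lambda^{-1}\ell[g]^2 .
\end{equation}
The same inequality holds with the weight $S^{1-j}$ deleted from both sides.

\subsection{Proof of Proposition \ref{loss}}
Let $j=e(k)$ and $p=p_\circ=j+1$. Define $Q(\lambda)$ to be the least number, not less than $1$, such that
\[
\int_{B_U}|Tf|^p\,d\mu\le Q(\lambda)\,\ell(U)\|f\|_1
\]
for all $\mu$, all squares $U$ with $\ell(U)\le1$, and all $f$ with $|f|\le1$ and $\supp\widehat f\subset\{|\eta|\le\lambda\}$. It is nondecreasing in $\lambda$, and finite by \eqref{triv}. We have to show that $Q(\lambda)\lesssim\lambda^{C\vep}$.

Consider a block $g$ at frequency $\lambda$. For $1\le i\le k$ we have $e(i)\le\min(j,i(i+1)/2)$. So Proposition \ref{tree} and \eqref{tomu} give
\begin{equation}\label{first}
\int_{B_U}|F|^{2j}S^{1-j}\,d\mu\lesssim K^C\ell[g]^2
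\end{equation}
when $\ell\ge K^2/\lambda$. For smaller $\ell$, \eqref{first} follows from $|F|^2\lesssim S$ and \eqref{triv}.

Take $\varphi\in\mathcal S(\R^d)$ with $\varphi\ge0$, $\varphi(0)>0$ and Fourier support in $\{|\eta|\le1/4\}$. Then $H\lesssim H\ast\lambda^d\varphi(\lambda\,\cdot)$, the convolution being in $y$. As $S=TH$, the definition of $Q$ and \eqref{H1} give
\begin{equation}\label{second}
\int_{B_U}S^p\,d\mu\lesssim K^CQ(\lambda/4)\,\ell[g]^2 .
\end{equation}
With $\vartheta=p/(2j)\in(1/2,1]$ we have $|F|^p=(|F|^{2j}S^{1-j})^\vartheta(S^p)^{1-\vartheta}$. By \eqref{first}, \eqref{second} and H\"older's inequality,
\[
\int_{B_U}|Tg|^p\,d\mu\lesssim K^CQ(\lambda/4)^{1/2}\,\ell[g]^2 .
\]
We sum over blocks by Lemma \ref{decomp}, after cutting $U_0$ into $K^2$ squares. For $|f|\le1$ with $\widehat f$ supported in $\mathbb A_\lambda$, this gives
\[
\int_{B_{U_0}}|Tf|^p\,d\mu\lesssim K^CQ(\lambda/4)^{1/2}\,\ell(U_0)\|f\|_1 .
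\]
A function with Fourier support in $\{|\eta|\le\lambda\}$ is the sum of a piece of bounded frequency and $O(\log\lambda)$ Littlewood--Paley pieces with frequencies in $\mathbb A_{\lambda'}$, $\lambda'\le2\lambda$. Hence $Q(\lambda)\lesssim\lambda^{C\vep}Q(\lambda)^{1/2}$, and the proposition follows. \qed

\section{A gain from the cinematic condition}\label{sec4}

\subsection{An estimate with frozen coefficients}
Fix $z_\circ\in2B$, write $Y^a(s)=Y^a(z_\circ,s)$, and put
\[
\alpha_\xi(s)=\xi\cdot Y^1(s),\qquad\beta_\xi(s)=\xi\cdot Y^2(s).
\]
For a large number $R_0$, let
\[
\mathcal C(s)=\{\xi\in\R^N:\ |\xi|\sim1,\ \alpha_\xi(s)=\beta_\xi(s)=0,\ |\alpha_\xi'(s)|\ge1/(2R_0)\}.
\]
Recall that $q=m(m+1)$. The constants below are uniform in $z_\circ$.

\begin{prop}\label{frozen}
There is a $\delta\in(0,1)$ with the following property. For every large $R$, with $R_0=R^\delta$, there is a partition of $I$ into intervals $J$ such that
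\[
\Big\|\sum_JE_J\Big\|_{L^q(\R^N)}^q\lesssim R_0^{-2}\sum_J\|E_J\|_2^2,\qquad E_J=\int_JE(\cdot,s)\,ds,
\]
whenever $|E|\le1$, $\|E(\cdot,s)\|_2^2\le R^N$, and $E(\cdot,s)$ has Fourier support in the $1/R$-neighborhood of $\mathcal C(s)$.
\end{prop}

We need the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}; for the dependence on the transversality see \cite[Theorem 3.6]{KLO}. Let $\Sigma_1,\dots,\Sigma_N\subset\R^N$ be graphs over unit balls, with bounded $C^2$ norms. Suppose that the determinant of any $N$ unit normals, one from each graph, is at least $\vartheta$ in modulus. If $E_i$ has Fourier support in the $1/R$-neighborhood of $\Sigma_i$, then
\begin{equation}\label{BCT}
\int_{\R^N}\prod_{i=1}^N|E_i|^{2/n}\le C\vartheta^{-C}R^{\frac1{2n}-\frac Nn}\prod_{i=1}^N\|E_i\|_2^{2/n}.
\end{equation}
This is the usual estimate on balls of radius $R$, with the loss fixed to be $R^{1/(2n)}$, summed over the balls.

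\begin{proof}[Proof of Proposition \ref{frozen}]
We use an integer $K_1\sim R^{\delta_1}$ and the number $R_1=K_1^{n_1}$. The integer $n_1$ will be chosen large, then $\delta_1$ small, and finally $\delta$ small. The exponents $C$ in this proof do not depend on these choices. We take the intervals $J$ of length $1/R_1$, fix $s_J\in J$, and write $\mathbf E=\sum E_J$.

For $|\xi|\lesssim1$, the set of $s$ with $|\alpha_\xi(s)|\le\tau$ and $|\alpha_\xi'(s)|\gtrsim1/R_0$ has measure $O(R_0^2\tau)$. Hence the $1/R_1$-neighborhoods of the Fourier supports of the $E_J$ have overlap $O(R_0^2)$. For the same reason, Plancherel's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{L2loc}
\|E_J\|_2^2\lesssim R_0^2R^{N-1}.
\end{equation}

\smallskip\noindent\emph{Caps.}
Take $\zeta\in C_c^\infty([-1,1])$ with $\sum_l\zeta(\cdot-l)=1$. Split $E_J=\sum_lE_{J,l}$, $|l|\lesssim R_0R_1$, by the multipliers $\zeta(R_1\beta_\xi'(s_J)/\alpha_\xi'(s_J)-l)$. We call the pairs $\omega=(J,l)$ caps. Each multiplier has the form $\zeta(x_2/x_1)$, with $x_1,x_2$ linear in $\xi$ and $1/R_0\lesssim|x_1|\lesssim1$, so its norm on $L^\infty$ is $O(\log R_0)$. Thus
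\[
|E_\omega|\lesssim R_0/R_1,\qquad\sum_l\|E_{J,l}\|_2^2\lesssim\|E_J\|_2^2 .
\]
Let $s(\xi)$ be the zero of $\alpha_\xi$ near $J$. The Fourier support of $E_J$ lies in the $1/R$-neighborhood of the hypersurface $\beta_\xi(s(\xi))=0$. The gradient of the defining function is $Y^2-(\beta_\xi'/\alpha_\xi')Y^1$, evaluated at $s(\xi)$, and its second derivatives are $O(R_0^3)$. Within distance $O(R_1^{-2})$ of the Fourier support of $E_\omega$, the gradient equals $\mathbf n_\omega+O(R_0^2/R_1)$, where
\[
\mathbf n_\omega=Y^2(s_J)-(l/R_1)Y^1(s_J).
\]

Tile $\R^N$ by cubes $\mathbf b$ of side $R_1$. A cap is \emph{significant} for $\mathbf b$ if $\|E_\omega\|_{L^q(\mathbf b)}\ge R_1^{-3}\|\mathbf E\|_{L^q(\mathbf b)}$. The norms of the other caps add up to at most $\frac12\|\mathbf E\|_{L^q(\mathbf b)}$. We call $\mathbf b$ \emph{narrow} if there is a unit vector $\nu$ such that
\begin{equation}\label{narrow}
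|\nu\cdot\mathbf n_\omega|\le\varrho:=R_0^3/R_1
\end{equation}
for all significant caps, and \emph{broad} otherwise.

\smallskip\noindent\emph{Broad cubes.}
Choose significant caps $\omega_1,\dots,\omega_N$ for which $|\det(\mathbf n_{\omega_i})|$ is maximal. Every significant $\mathbf n_\omega$ is a combination of the $\mathbf n_{\omega_i}$ with coefficients of modulus at most $1$. So the least singular value of $(\mathbf n_{\omega_i})$ is at least $\varrho/N$. This bound survives, up to a factor $2$, perturbations of size $O(R_0^2/R_1)$. Hence the $N$ pieces of hypersurface are transversal with $\vartheta\ge R_1^{-N}$.

Since $|E_\omega|\le1$ and $q/N\ge2/n$, we have
\[
\int_{\mathbf b}|\mathbf E|^q\lesssim R_1^C\prod_i\sup_{\mathbf b}|E_{\omega_i}|^{2/n}.
\]
As $E_\omega$ has bounded Fourier support, for every $w\in\mathbf b$
\[
\sup_{\mathbf b}|E_\omega|^{2/n}\lesssim\int|E_\omega(w+w')|^{2/n}(1+|w'|/R_1)^{-2N}dw' .
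\]
Thus the sum over broad cubes is controlled by the left side of \eqref{BCT} for translates of the $E_{\omega_i}$. To apply \eqref{BCT}, we cut the Fourier supports into pieces of diameter $R_1^{-2}$ and dilate them to unit size, which makes the $C^2$ norms bounded. All this costs $R_1^C$. Using \eqref{L2loc} and $N-1=n$, we get
\[
\sum_{\mathbf b\text{ broad}}\int_{\mathbf b}|\mathbf E|^q\lesssim R_1^CR^{\frac1{2n}-\frac Nn}\max_J\|E_J\|_2^{2+\frac2n}\lesssim R_1^CR^{-\frac1{2n}}\sum_J\|E_J\|_2^2 .
\]

\smallskip\noindent\emph{Narrow cubes.}
Fix a narrow cube $\mathbf b$ and its vector $\nu$. Let $\phi_{\mathbf b}$ be a Schwartz function adapted to $\mathbf b$, at least $1$ on $\mathbf b$, with Fourier support in the ball of radius $1/R_1$. Call $J$ \emph{exceptional} if $|\alpha_\nu(s_J)|+|\beta_\nu(s_J)|\le1/K_1$. As $\gamma$ is of type $k$, the exceptional intervals have total length $O(K_1^{-1/k})$. By $|E|\le1$ and orthogonality,
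\begin{equation}\label{exc}
\int_{\mathbf b}\Big|\sum_{J\text{ exceptional}}E_J\Big|^q\lesssim K_1^{-1/k}R_0^2\sum_J\|\phi_{\mathbf b}E_J\|_2^2 .
\end{equation}

For any other $J$, let $\mathcal E_J$ be $\phi_{\mathbf b}$ times the sum of the significant $E_{J,l}$. Condition \eqref{narrow} reads $|\beta_\nu(s_J)-(l/R_1)\alpha_\nu(s_J)|\le\varrho$. It forces $|\alpha_\nu(s_J)|\gtrsim1/(K_1R_0)$, so it allows only $O(K_1R_0^4)$ values of $l$. Therefore
\begin{equation}\label{size}
|\mathcal E_J|\lesssim K_1R_0^5/R_1,\qquad\|\mathcal E_J\|_2^2\lesssim K_1R_0^4\sum_l\|\phi_{\mathbf b}E_{J,l}\|_2^2 .
\end{equation}
Put $W_\xi=W_{\nu,\xi}(z_\circ,\cdot)=\alpha_\nu\beta_\xi-\beta_\nu\alpha_\xi$, which is linear in $\xi$. On the Fourier support of $\mathcal E_J$, both $\alpha_\xi(s_J)$ and $\beta_\xi(s_J)$ are $O(1/R_1)$, and hence $|\nu\wedge\xi|\gtrsim1/K_1$. So \eqref{narrow} and \eqref{cin} give
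\[
|W_\xi(s_J)|+|W_\xi'(s_J)|\lesssim\varrho,\qquad\max_{2\le r\le m}|W_\xi^{(r)}(s_J)|\gtrsim1/K_1 .
\]
The gain will come from this approximate double zero.

By partitions of unity in the linear forms $W_\xi^{(r)}(s_J)$, $2\le r\le m$, we split the family $(\mathcal E_J)$ into $O(K_1^C)$ families. Each of them satisfies \eqref{size}, and on its Fourier supports
\[
W_\xi^{(r)}(s_J)=c_r+O(K_1^{-m}|c_r|+\varrho),\qquad0\le r\le m,
\]
where the $c_r$ are independent of $J$ and $c_0=c_1=0$. Fix one such family and keep the notation $\mathcal E_J$. We use the notions of Section \ref{sec22} with $(K,k,b)$ replaced by $(K_1,m,m+1)$. Note that $L(1)\gtrsim1/K_1$, and that $i(\theta)\ge2$ at every scale.

Let $\theta$ be a regular scale with $L(\theta)\ge K_1^m\varrho$, and let $i=i(\theta)$. Let $I'$ be an interval of length $\theta$ in the $K_1$-adic subdivision, fix $s'\in I'$, and put $\mathcal E_{I'}=\sum_{J\subset I'}\mathcal E_J$. For $J\subset I'$, Taylor's formula shows that on the Fourier support of $\mathcal E_J$
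\[
\big(L(\theta)^{-1}\theta^lW_\xi^{(l)}(s')\big)_{0\le l<i}=\pm\mathbf m_i\Big(\frac{s'-s_J}\theta\Big)+O(K_1^{-m}).
\]
The left side is a linear function of $\xi$ which does not depend on $J$. So \eqref{BDG}, used with $\vep=1/n_1$, together with Fubini's theorem and H\"older's inequality, gives
\[
\|\mathcal E_{I'}\|_q^q\lesssim K_1^{\frac1{n_1}+q-1-\frac{i(i+1)}2}\sum_{I''}\|\mathcal E_{I''}\|_q^q,
\]
where $I''$ runs over the $K_1$ children of $I'$. At irregular scales we use H\"older's inequality alone, with constant $K_1^{q-1}$.

We stop at the first scale $\theta_1$ with $L(\theta_1)<K_1^m\varrho$. As $L(\theta)\lesssim\theta^2$, we have $\theta_1\ge1/R_1$, and we pass from $\theta_1$ to $1/R_1$ by H\"older's inequality. Since $i(i+1)/2\ge3i/2$ for $i\ge2$, \eqref{tele} and \eqref{size} yield
\begin{align*}
\Big\|\sum_J\mathcal E_J\Big\|_q^q&\lesssim K_1^CR_1^{q-1}\varrho^{3/2}\sum_J\|\mathcal E_J\|_q^q\\
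&\lesssim(K_1R_0)^CR_1^{-1/2}\sum_\omega\|\phi_{\mathbf b}E_\omega\|_2^2 .
\end{align*}

We sum this estimate and \eqref{exc} over the narrow cubes and add the broad ones. The result is
\[
\|\mathbf E\|_q^q\lesssim\Big(R_1^CR^{-\frac1{2n}}+K_1^{-\frac1k}R_0^2+(K_1R_0)^CR_1^{-\frac12}\Big)\sum_J\|E_J\|_2^2 .
\]
Choosing $n_1$, $\delta_1$ and $\delta$ in this order, we make the constant $O(R_0^{-2})$.
\end{proof}

\subsection{Proof of Proposition \ref{gain}}
We work in the general setting $\Lambda=\lambda^{1/2}$, which applies to every $\gamma$. Put $R=\lambda^{1/4}$ and $R_0=R^\delta$, and apply Lemma \ref{decomp} to squares $U_0$ of side $1/K$. All the blocks then have $\ell\gtrsim\lambda^{-1/2}/K$. We show that each of them satisfies
\begin{equation}\label{goal}
\int_{\Omega_{1/4}}|F|^q\,dz\lesssim K^CR_0^{-1/k}\lambda^{-1}\ell[g]^2 .
\end{equation}
By the unweighted form of \eqref{tomu} and Lemma \ref{decomp}, this implies $\int|Tf|^qd\mu\lesssim K^CR_0^{-1/k}\|f\|_1$. The proposition follows on taking $\vep$ small.

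\smallskip\noindent\emph{Case 1: $|c_1|\le\lambda/R_0$.}
At the scales $\theta\ge R_0^{-1/k}$ we have $L(\theta)\gtrsim\lambda\theta^k\gg|c_1|\theta$, so $i(\theta)\ge2$. Also \eqref{go} holds at these scales. Since $i(i+1)/2\ge e(i)+1$ for $i\ge2$, \eqref{count} gives $\Delta_{q/2}\lesssim K^CR_0^{-1/k}(\lambda\ell)^{-1}$. As $S\lesssim K^2$, \eqref{goal} follows from Proposition \ref{tree} with $j=q/2$.

\smallskip\noindent\emph{Case 2: $|c_1|>\lambda/R_0$.}
By symmetry we may assume $a=1$. Here $L(\theta)\ge\lambda\theta/R_0\ge K^b\theta\Lambda$ at all scales. So $L(\theta_\ast)<K^b/\ell$, and $\Delta_1=\theta_\ast\le K^bR_0/(\lambda\ell)$. Let $J$ run over the intervals of Proposition \ref{frozen}. Each $\mathbf 1_J(s)g(s,y)$ is a block with the same data, and Proposition \ref{tree} with $j=1$ gives
\begin{equation}\label{L2}
\sum_J\int_{\Omega_{1/2}}|F_J|^2\,dz\lesssim K^CR_0\lambda^{-1}\ell[g]^2 .
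\end{equation}

Cover $\Omega_{1/4}$ by boundedly overlapping balls of radius $KR/\lambda$. For the ball with center $z_\circ$, put
\[
E(w,s)=\phi\big(|w|/(KR)\big)\,g\big(s,\pi(z_\circ+w/\lambda,s)\big).
\]
On this ball the phase $\eta\cdot\pi(z_\circ+w/\lambda,s)$ is affine up to $O(|w|^2/\lambda)$, and its gradient at $w=0$ is $\xi=\lambda^{-1}(\partial_z\pi)^{t}\eta$. By \eqref{block}, $\xi\in\mathcal C(s)$ for all frequencies $\eta$ which occur. The amplitudes $\widetilde\chi_\kappa$ vary on the scale $|w|\sim\lambda^{1/2}$. Integration by parts therefore shows that $E(\cdot,s)$ has Fourier support in the $1/R$-neighborhood of $\mathcal C(s)$, up to an error whose $L^2$ and $L^\infty$ norms are $O(\lambda^{-L_0}(\sum_\kappa\|G_\kappa(s,\cdot)\|_2^2)^{1/2})$.

After removing the error and dividing by a constant multiple of $K^C$, we may apply Proposition \ref{frozen}. Summing over the balls, we obtain
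\[
\int_{\Omega_{1/4}}|F|^q\,dz\lesssim K^CR_0^{-2}\sum_J\int_{\Omega_{1/2}}|F_J|^2\,dz+\lambda^{-L_0}[g]^2 .
\]
Together with \eqref{L2}, this proves \eqref{goal}. \qed

\section{Proof of Theorem \ref{main}}\label{sec5}

\subsection{Sufficiency}
Let $P_\lambda$ be a Littlewood--Paley projection in $y$ onto $\mathbb A_\lambda$. If $|f|\le1$, then $|TP_\lambda f|\lesssim1$. So Propositions \ref{loss} and \ref{gain} and H\"older's inequality show that, for each $p_\circ<p<\infty$, there is a $\delta_p>0$ with
\[
\|TP_\lambda f\|_{L^p(\mu)}\lesssim\lambda^{-\delta_p}\|f\|_1^{1/p},\qquad|f|\le1 .
\]
These are restricted type estimates. Real interpolation turns them into $\|TP_\lambda f\|_{L^p(\mu)}\lesssim\lambda^{-\delta_p}\|f\|_p$, with a possibly smaller $\delta_p>0$.

Expanding the amplitude of $A$ in a Fourier series in $z$, we write it as $\sum_le_l(z)\psi_l(s)$ with $|e_l|=1$ and $\sum\|\psi_l\|_\infty<\infty$. Multiplication by $\psi_l(s)$ commutes with $P_\lambda$, so
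\begin{equation}\label{final}
\|AP_\lambda f\|_{L^p(\mu)}\lesssim\lambda^{-\delta_p}\|f\|_p .
\end{equation}
For any measurable function $t(x)$, the image of Lebesgue measure under $x\mapsto(x,t(x))$, restricted to $B$, is a bounded multiple of an admissible $\mu$. Hence \eqref{final} holds with $\|MP_\lambda f\|_p$ on the left. Summing over dyadic $\lambda$ and adding the part of bounded frequency, we obtain (i) and (ii). \qed

\subsection{Proof of Corollary \ref{small}}
Suppose that the full Fourier transform of $f$ is supported in $\{|\xi|\sim\lambda\}$. The part of $f$ whose $y$-frequency is much smaller than $\lambda$ contributes $O(\lambda^{-L_0})$, by integration by parts in $s$. Thus \eqref{final} gives
\begin{equation}\label{dyad}
\|Mf\|_p\lesssim\lambda^{-\delta_p}\|f\|_p .
\end{equation}
On the right we may insert a fixed Schwartz weight which has compact Fourier support and does not vanish on $\gamma(\supp\psi)$, because its reciprocal can be absorbed into the amplitude. All constants depend only on finitely many derivatives of $\gamma$ and $\psi$, and on the lower bounds in \eqref{basic}, \eqref{type} and \eqref{cin}.

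Now let $t\sim2^{-l}$ and let $x$ lie in a cube of side $2^{-l}$ centered at $x_\circ$. Dilation by $2^l$ turns the family in the corollary into $x-t\,c(x_\circ+2^{-l}x,2^{-l}t,s)$, with $t\sim1$. For large $l$ these families are uniformly close to families of the form \eqref{dil}. So \eqref{dyad} holds uniformly for them, with $k=n-1$.

We sum over the cubes. The supremum over $t\sim2^{-l}$, acting on the Littlewood--Paley piece $f_{l+j}$ of frequency $2^{l+j}$, $j\ge0$, then has norm $O(2^{-j\delta_p})$. The frequencies below $2^l$ contribute at most a multiple of the Hardy--Littlewood maximal function. Since $\sum_l\|f_{l+j}\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$, we may replace the supremum in $l$ by an $\ell^p$ sum and then sum in $j$. \qed

\subsection{Necessity}
Let $\psi\ge0$ and $\psi\not\equiv0$. The vector $\partial_t$ cannot lie in $P(z,s)$ for all $s$ in an interval, since otherwise $W_{\nu,\xi}$ would vanish there for all $\nu,\xi$ orthogonal to $\partial_t$. So there is a point $(z_\circ,s_\circ)$ at which $\psi>0$ and, in the notation of Section \ref{sec21}, $\eta\cdot\partial_t\pi\ne0$ for some $\eta$. Put
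\[
\Psi(s,y)=\eta\cdot(y-\pi(z_\circ,s))+(s-s_\circ)^2 .
\]
For $z$ near $z_\circ$, the function $s\mapsto\Psi(s,\pi(z,s))$ has a nondegenerate critical point near $s_\circ$. Its critical value vanishes at $z_\circ$ and has a nonzero $t$-derivative there. Thus for every $x$ near $x_\circ$ there is a $t$ for which this function has a double zero.

Let $f=|\Psi|^{-1/2}\big|\log|\Psi|\big|^{-1}$ on a small neighborhood of $\gamma(z_\circ,s_\circ)$, and $f=0$ elsewhere. Since $\nabla\Psi\ne0$, $f$ belongs to $L^p$ for $p\le2$. On the other hand, $Mf=\infty$ near $x_\circ$, because $|s|^{-1}|\log|s||^{-1}$ is not integrable at $0$. Approximating $f$ from below by smooth functions, we see that the maximal estimate fails for $p\le2$. \qed

\begin{thebibliography}{99}
\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman, A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. 147 (2025).
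\bibitem{BHS} D. Beltran, J. Hickman, C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE 13 (2020).
\bibitem{BCT} J. Bennett, A. Carbery, T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{B1} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986).
\bibitem{B2} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. 1 (1991).
\bibitem{BDG} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).
\bibitem{BG} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang, P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.
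\bibitem{G6} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague, H. Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.
\bibitem{GGW} S. Gan, S. Guo, H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, arXiv:2211.09508.
\bibitem{GMO} S. Gan, D. Maldague, C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.
\bibitem{GOS} S. Gan, C. Oh, J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020).
\bibitem{KLO} H. Ko, S. Lee, S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022).
\bibitem{KLO2} H. Ko, S. Lee, S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi 11 (2023).
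\bibitem{MSS} G. Mockenhaupt, A. Seeger, C. D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. 6 (1993).
\bibitem{OW} C. Oh, J. Woo, \emph{Improved $L^p$ bounds for the helical maximal function in dimensions $n\ge5$}, arXiv:2609.17466.
\bibitem{PS} M. Pramanik, A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).
\bibitem{PS2} M. Pramanik, A. Seeger, \emph{$L^p$-Sobolev estimates for a class of integral operators with folding canonical relations}, J. Geom. Anal. 31 (2021).
\bibitem{So} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. 104 (1991).
\bibitem{Tr} H. Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, Basel, 1983.
\end{thebibliography}

\end{document}
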